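\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

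\begin{document}
\title[Critical limits of particle-based reaction-diffusion models]{Reggeon Field Theory as the Critical Limit of Particle-Based Stochastic Reaction-Diffusion Models in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near an extinction threshold, mean field equations fail to describe the long-time behavior of particle-based stochastic reaction-diffusion (PBSRD) models. Janssen and Grassberger predicted that the correct continuum description is Reggeon field theory, the field theory of directed percolation. In two dimensions this is a stochastic PDE with square root noise whose solution is too rough to be squared. We construct it on $\R^2$ as the unique solution of a renormalized martingale problem, and show that it is self-dual. We prove that it is the large-population limit of the volume reactivity PBSRD model for general networks of first and second order reactions at a nondegenerate extinction threshold. For system size $\gamma$, the limit holds in a window of width $1/\gamma$, displaced from the mean field threshold by an explicit multiple of $\gamma^{-1}\log\gamma$.
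\end{abstract}
\maketitle

\section{Introduction}

Many biological processes involve molecules that promote their own production, such as a membrane protein that activates further copies of itself. The state with no such molecules is absorbing, and as the rate constants vary the system passes through an extinction threshold. Particle-based stochastic reaction-diffusion (PBSRD) models describe these systems by following every molecule. In the volume reactivity model of Doi~\cite{Doi}, molecules are Brownian points, and two reactants react at a rate depending on their separation. Such models are expensive to simulate, and one would like to know which continuum equation can replace them.

Isaacson, Ma and Spiliopoulos~\cite{IMS} proved that, as the system size $\gamma$ tends to infinity, the concentration fields converge to solutions of deterministic partial integro-differential equations. Their theorem concerns bounded times and networks with bounded total concentration. They note that stochastic as well as deterministic PDEs are commonly used as coarse-grainings, with little rigorous support. Related work provides convergence rates~\cite{LLN}, local reaction-diffusion limits~\cite{IMS2}, Gaussian fluctuations~\cite{HIMS} and an extension to Langevin dynamics~\cite{ILS}. In all of these results the noise is a small correction to the mean field. At an extinction threshold the growth rate vanishes, and over long times the noise is as strong as the nonlinearity.

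For this regime there is a classical prediction. Janssen~\cite{Janssen} and Grassberger~\cite{Grassberger} conjectured that generic continuous transitions into an absorbing state are all described by the same theory, and this was extended to several species in~\cite{GLB}. The theory is Reggeon field theory, which also describes directed percolation~\cite{CS}. Its Langevin form is
\begin{equation}\label{eq:formal}
\partial_t u=D\Delta u+\theta u-b\,u^2+\sqrt{2\sigma u}\,\dot W,
\end{equation}
with $\dot W$ a space-time white noise. In one dimension \eqref{eq:formal} has continuous solutions, and Mueller and Tribe~\cite{MT} derived it from the long-range contact process. In higher dimensions the solution for $b=0$ is super-Brownian motion, a singular measure, and $u^2$ has no meaning. Durrett and Perkins~\cite{DP} showed that long-range contact processes then converge to super-Brownian motion, on a time scale at which the interaction only shifts the growth rate. To our knowledge, the nonlinear equation has been neither constructed nor derived from a particle system in any dimension above one. We do both in two dimensions.

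To illustrate the result, consider the network
\[
\mathrm A\to 2\mathrm A,\qquad \mathrm A\to\varnothing,\qquad \mathrm A+\mathrm A\to\mathrm A,
\]
with rates $1+\lambda$, $1$ and $\gamma^{-1}K(x-x')$ respectively. Take unit diffusivity, and place offspring at the position of their parent. The mean field threshold is $\lambda=0$. Writing $\gamma_{\mathrm E}$ for Euler's constant, choose instead
\begin{equation}\label{eq:exwindow}
\gamma\lambda=\frac1{8\pi}\int_{\R^2}K(z)\Big(\log\frac{8\gamma}{|z|^2}-\gamma_{\mathrm E}\Big)dz+\theta .
\end{equation}
We prove that the rescaled concentration $\gamma^{-1}\sum_a\delta_{X_a(\gamma t)/\sqrt\gamma}$ converges to the unique solution of
\[
\partial_tu=\Delta u+\theta u-b\,\wick{u^2}+\sqrt{2u}\,\dot W,\qquad
\wick{u^2}=\lim_{\eta\to0}\Big[(e^{\eta\Delta}u)^2-\frac{\log(1/\eta)}{4\pi}\,e^{\eta\Delta}u\Big],
\]
where $b=\frac12\int K$. In the same units, the positive steady state of the mean field equation is $\gamma\lambda/b$, which diverges like $(4\pi)^{-1}\log\gamma$.

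Our main result, Theorem~\ref{thm:main}, gives the same limit for networks with any number of species, unequal diffusivities and general second order reactions. The network enters only through $D$, $\sigma$, $b$ and the position of the window. No monotonicity, reversibility or duality is assumed for the particle system. The theorem establishes the Janssen--Grassberger prediction in two dimensions in the sense of weak universality, that is, for $\gamma\to\infty$.

The result parallels the derivation of the $\Phi^4_2$ equation~\cite{DD} from the Ising--Kac model by Mourrat and Weber~\cite{MW}. There the noise is additive and the limit is a pathwise function of it. Here the noise coefficient is the square root of a measure, so we work with martingale problems. The central estimate, Proposition~\ref{prop:quad}, expresses a quadratic observable at a fine scale through the square of the density at a coarser scale and an earlier time. It is related to Tanaka formulas for collision local times~\cite{BEP} and to Rosen's renormalization for superprocesses~\cite{Rosen}. Our a priori bound uses Nelson's observation~\cite{Nelson} that a renormalized polynomial is bounded below by a power of the logarithm of the cutoff. Uniqueness comes from an approximate duality, a method used by Mytnik~\cite{Mytnik} for the competing superprocesses of Evans and Perkins~\cite{EP}. Self-duality of \eqref{eq:formal} is known in one dimension~\cite{HT} and on lattices~\cite{HW}.

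We do not treat three dimensions, where power counting predicts a second divergent counterterm. Nor do we study the long-time behavior of the limit, which is where the critical exponents of directed percolation should appear.

Sections~\ref{S:notation} and~\ref{S:generator} introduce the notation and the rescaled process, and Section~\ref{S:assumptions} lists our assumptions. Section~\ref{S:main} states the main result and gives examples. Section~\ref{S:proof} contains the proof. The appendices establish heat kernel estimates and a reduction to smooth reaction kernels.

\section{Notation and preliminary definitions}\label{S:notation}

There are $J$ species $S_1,\dots,S_J$ in $\R^2$ and finitely many reactions
\[
\sum_j\alpha_{\ell j}S_j\to\sum_j\beta_{\ell j}S_j ,
\]
each with one or two reactants and at most two products. The sets of first and second order reactions are $\cL_1$ and $\cL_2$. The reactant of $\ell\in\cL_1$ has species $i_\ell$, and its products have species $j_{\ell a}$. The reactants of $\ell\in\cL_2$ have species $i_\ell$ and $i'_\ell$.

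The state of a molecule is a point $\xi=(x,i)$ of $E=\R^2\times\{1,\dots,J\}$, and $\xi-y=(x-y,i)$. For $m\in\R^J$ and a function $g$ on $\R^2$, we write $mg$ for the function $(x,i)\mapsto m_ig(x)$. A signed measure $R$ on $E$ has components $R^j$, and we set $|R|=\sum_j|R^j|$. Integrals and dual pairings are written $\la R,f\ra$. The space of nonnegative Radon measures on $\R^2$, with the vague topology, is $\cM$.

Throughout, $\eps=\gamma^{-1/2}$. For a configuration $\mu=\eps^2\sum_a\delta_{\xi_a}$, the pair measure is $\mu^{(2)}=\eps^4\sum_{a\ne a'}\delta_{(\xi_a,\xi_{a'})}$.

\section{Generator and process level description}\label{S:generator}

Molecules of $S_j$ diffuse with generator $D_j\Delta$, where $D_j>0$. A reactant of $\ell\in\cL_1$ at $X$ reacts at rate $k_\ell+\lambda k_\ell'$, and its products are placed at $X+z_{\ell a}$ with random displacements $z_{\ell a}$. Here $\lambda$ is a small control parameter. Each unordered pair of reactants of $\ell\in\cL_2$, at $X$ and $X'$, reacts at rate $\gamma^{-1}K_\ell(X-X')$. This is the scaling of~\cite{IMS}. Second order reactions do not increase the number of molecules, so the process does not explode.

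If molecule $a$ has position $X_a$ and species $j_a$, we set
\[
\mu_t=\eps^2\sum_a\delta_{(\eps X_a(\gamma t),\,j_a)},\qquad \Lambda=\gamma\lambda .
\]
In these variables, first order reactions have rates $\eps^{-2}k_\ell+\Lambda k'_\ell$ and a pair reacts at rate $K_\ell((x-x')/\eps)$. Diffusion and the rates $\eps^{-2}k_\ell$ act on linear observables through
\[
\cG f(x,i)=D_i\Delta f(x,i)+\eps^{-2}\sum_{\ell\in\cL_1:\,i_\ell=i}k_\ell\,\E\Big[\sum_af(x+\eps z_{\ell a},j_{\ell a})-f(x,i)\Big].
\]
Let $\sT_r=e^{r\cG}$. We call the remaining terms, namely the corrections $\Lambda k_\ell'$ and the second order reactions, the \emph{slow reactions}. Their contribution to the drift of $\la\mu_t,f\ra$ is $\la R_t,f\ra$, for a signed measure $R_t$ on $E$. For $t_0\le t\le t_*$, It\^o's formula gives
\begin{equation}\label{eq:mild}
\la\mu_t,\sT_{t_*-t}f\ra=\la\mu_{t_0},\sT_{t_*-t_0}f\ra+\int_{t_0}^t\la R_s,\sT_{t_*-s}f\ra\,ds+M_t ,
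\end{equation}
where $M$ is a martingale.

For a symmetric function $\psi$ on $E\times E$, put $\psi_r=(\sT_r\otimes\sT_r)\psi$ and
\[
\cB\psi(x,i)=\sum_{\ell\in\cL_1:\,i_\ell=i}k_\ell\,\E\sum_{a\neq a'}\psi\big((x+\eps z_{\ell a},j_{\ell a}),(x+\eps z_{\ell a'},j_{\ell a'})\big).
\]
Applying It\^o's formula to $\la\mu_s^{(2)},\psi_{t-s}\ra$ gives
\begin{equation}\label{eq:pair}
\la\mu_t^{(2)},\psi\ra=\la\mu^{(2)}_{t-h},\psi_h\ra+\int_0^h\Big(\la\mu_{t-r},\cB\psi_r\ra+2\la R_{t-r}\otimes\mu_{t-r},\psi_r\ra+\mathcal D_r\Big)dr+M,
\end{equation}
where $M$ is a martingale increment over $[t-h,t]$. The term with $\cB$ counts the pairs created by branching. The term $\mathcal D_r$ corrects for pairs whose two members take part in the same slow reaction. Each slow reaction contributes to it, with its rate, a bounded number of terms $\pm\eps^4\psi_r$ evaluated at its reactants and products.

\section{Assumptions on reaction functions and placement densities}\label{S:assumptions}

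\begin{assumption}\label{as:kernels}
For $\ell\in\cL_1$, we have $k_\ell>0$, and the joint law of the displacements $(z_{\ell a})_a$ has bounded support and is invariant under rotations. For $\ell\in\cL_2$, the kernel $K_\ell\geq 0$ is even, bounded, compactly supported and of bounded variation. The products are placed, by any rule, within a fixed distance of the reactants.
\end{assumption}

This includes Doi's kernel, a multiple of the indicator function of a disc. The linearization of the rate equations at the empty state, for $\lambda=0$, is the matrix
\[
A_{ij}=\sum_{\ell\in\cL_1:\,i_\ell=i}k_\ell(\beta_{\ell j}-\delta_{ij}).
\]

\begin{assumption}\label{as:critical}
The kernel of $A$ is spanned by a vector $w$ with positive entries.
\end{assumption}

This holds if $A$ is irreducible with principal eigenvalue zero. The matrix $(w_i^{-1}A_{ij}w_j)$ generates a Markov chain with one closed class. Hence zero is a simple eigenvalue of $A$, the other eigenvalues have negative real parts, and there is a unique $\varpi\ge0$ with $\varpi A=0$ and $\varpi\cdot w=1$.

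Reaction $\ell$ changes the total $w$-weight by $e_\ell=\sum_jw_j(\beta_{\ell j}-\alpha_{\ell j})$. Define
\begin{align*}
d_i&=w_iD_i+\frac14\sum_{\ell\in\cL_1:\,i_\ell=i}k_\ell\,\E\sum_aw_{j_{\ell a}}|z_{\ell a}|^2, & D&=\varpi\cdot d,\\
\sigma_i&=\frac12\sum_{\ell\in\cL_1:\,i_\ell=i}k_\ell e_\ell^2, & \sigma&=\sum_i\varpi_i\sigma_i,\\
q_{ij}&=\frac12\sum_{\ell\in\cL_2:\,\{i_\ell,i'_\ell\}=\{i,j\}}e_\ell K_\ell, & b&=-\sum_{i,j}\varpi_i\varpi_j\int q_{ij}.
\end{align*}

\begin{assumption}\label{as:nondeg}
We have $\sigma>0$, $b>0$ and $\sum_{\ell\in\cL_1}k'_\ell\varpi_{i_\ell}e_\ell=1$.
\end{assumption}

The first condition says that the critical mode branches. The other two say that the rate equations have a forward transcritical bifurcation at $\lambda=0$, and they fix the unit of $\lambda$. For $\ell\in\cL_1$,
\[
e_\ell^2=\sum_{a\ne a'}w_{j_{\ell a}}w_{j_{\ell a'}}+\Big(\sum_aw_{j_{\ell a}}^2-w_{i_\ell}^2\Big)-2w_{i_\ell}e_\ell .
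\]
Sum this against $k_\ell\varpi_{i_\ell}$. The last two terms vanish because $\varpi A=0$ and $Aw=0$, so
\begin{equation}\label{eq:sigma}
\sum_i\varpi_i\,\cB(w\otimes w)(x,i)=2\sigma .
\end{equation}

\begin{assumption}\label{as:initial}
Initially the species form independent Poisson processes with intensities $\rho_j(X/\sqrt\gamma)\,dX$, where $0\le\rho_j\in C_c(\R^2)$.
\end{assumption}

Two further constants locate the critical window. Regard $q$ as the function $q_{ij}(x-x')$ on $E\times E$. With $\cB$ and $\sT_r$ taken at $\eps=1$, let $\mathsf m(r)=\sum_i\varpi_i\,\cB q_r(0,i)$, and set
\begin{equation}\label{eq:c0}
c_*=\frac{\sigma}{4\pi D},\qquad c_0=-\lim_{s\to\infty}\Big(\int_0^s\mathsf m(r)\,dr+bc_*\log s\Big).
\end{equation}
The limit exists by \eqref{eq:masym} below.

\section{Main result and examples}\label{S:main}

Let $P_t=e^{tD\Delta}$, with kernel $p_t$, and for a measure $u$ put
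\[
Q_\eta(u)=(P_\eta u)^2-c_*\log(1/\eta)\,P_\eta u .
\]

\begin{definition}\label{def:sol}
A continuous adapted $\cM$-valued process $u$ is a solution of
\begin{equation}\label{eq:rft}
\partial_tu=D\Delta u+\theta u-b\,\wick{u^2}+\sqrt{2\sigma u}\,\dot W
\end{equation}
if the following hold for every $T<\infty$.
\begin{enumerate}
\item We have $\sup_{t\le T}\E\la u_t,1\ra^4<\infty$, and $Q_\eta(u)$ converges in $L^2(\Omega\times[0,T];H^{-1/2}(\R^2))$ as $\eta\to0$. The limit is denoted by $\wick{u^2}$.
\item For each $g\in C_c^\infty(\R^2)$,
\[
M_t(g)=\la u_t-u_0,g\ra-\int_0^t\Big(\la u_s,D\Delta g+\theta g\ra-b\la\wick{u_s^2},g\ra\Big)ds
\]
is a martingale with quadratic variation $2\sigma\int_0^t\la u_s,g^2\ra\,ds$.
\end{enumerate}
\end{definition}

\begin{theorem}[Main result]\label{thm:main}\
\begin{enumerate}
\item[(a)] Let $D,\sigma,b>0$ and $\theta\in\R$. For every initial density $0\le f\in C_c(\R^2)$, equation \eqref{eq:rft} has a solution, which is unique in law. It is a Markov process. It is also self-dual: for $0\le f,g\in C_c(\R^2)$ and $t\geq0$,
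\begin{equation}\label{eq:dual}
\E_f\exp\Big(-\frac b\sigma\la u_t,g\ra\Big)=\E_g\exp\Big(-\frac b\sigma\la u_t,f\ra\Big).
\end{equation}
\item[(b)] Let Assumptions~\ref{as:kernels}--\ref{as:initial} hold, and let $\lambda$ depend on $\gamma$ in such a way that
\begin{equation}\label{eq:window}
\theta_\gamma:=\gamma\lambda-bc_*\log\gamma-c_0\longrightarrow\theta\qquad\text{as }\gamma\to\infty.
\end{equation}
Then $u^\gamma=\sum_jw_j\mu^j$ converges in distribution, in the Skorokhod space $\mathbb D_{\cM}[0,\infty)$, to the solution of \eqref{eq:rft} with initial density $\sum_jw_j\rho_j$. For each $t>0$ and each $j$, we have $\mu_t^j-\varpi_ju^\gamma_t\to0$ vaguely in probability.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:tight} the processes $u^\gamma$ are tight, and by Proposition~\ref{prop:ident} every limit point is a solution. The last assertion of (b) is \eqref{eq:U4}. The network of the introduction, with birth rate $\sigma+\lambda$ and death rate $\sigma$, realizes any prescribed $D,\sigma,b,\theta$. This gives existence in (a). Proposition~\ref{prop:unique} gives uniqueness, the Markov property and \eqref{eq:dual}. Uniqueness then implies convergence of the whole family.
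\end{proof}

\begin{remark}
The limit is not a superprocess. If it had the branching property, then \eqref{eq:dual} applied to $f$ and $2f$ would force $\la u_t,f\ra$ to be deterministic under $\BP_g$. For $g\neq0$ this contradicts the nonzero quadratic variation. Also, the martingale problem recovers $\theta$ from the law of a nonzero solution. Different values of $\theta$ therefore give different limits, and the critical window has width exactly of order $1/\gamma$.
\end{remark}

\begin{example}
For the network of the introduction, $w=\varpi=D=\sigma=1$ and $q=-K/2$. Thus $\mathsf m(r)=-\int Kp_{2r}$. Since
\[
8\pi\int_0^sp_{2r}(z)\,dr=\log(8s/|z|^2)-\gamma_{\mathrm E}+o(1),
\]
the window \eqref{eq:window} is \eqref{eq:exwindow}. Replacing $\mathrm A+\mathrm A\to\mathrm A$ by $\mathrm A+\mathrm A\to\varnothing$ doubles $b$ and $c_0$.
\end{example}

\begin{example}
Replace $\mathrm A+\mathrm A\to\mathrm A$ by the reversible dimerization $\mathrm A+\mathrm A\rightleftarrows\mathrm C$, with kernel $K$ and dissociation rate $k_-$. Add $\mathrm C\to\mathrm A$ at rate $k_d$. Then $\varpi=(1,0)$ and $w=(1,(2k_-+k_d)/(k_-+k_d))$. The limit has $D=\sigma=1$ and $b=\frac{k_d}{2(k_-+k_d)}\int K$.
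\end{example}

\begin{example}
Take $\mathrm A\to\mathrm B$ and $\mathrm B\to\varnothing$ at rate $1$, $\mathrm B\to\mathrm A+\mathrm B$ at rate $1+2\lambda$, and $\mathrm A+\mathrm B\to\varnothing$ with kernel $K$. Place products at the position of the reactant. Then $w=(1,1)$ and $\varpi=(\frac12,\frac12)$. The limit has $D=\frac12(D_{\mathrm A}+D_{\mathrm B})$, $\sigma=\frac12$ and $b=\frac12\int K$.
\end{example}

\section{Details of the proof of Theorem~\ref{thm:main}}\label{S:proof}

Fix $T<\infty$ and $\kappa=10^{-3}$, and let $\gamma$ be large. We assume that $|\nabla K_\ell|\le C\gamma^{20}$, allowing $K_\ell$ to depend on $\gamma$ with fixed integral and uniformly bounded size and support. Appendix~\ref{A:BV} reduces the general case to this one. Constants $C$ may depend on the network, the initial densities, $\theta$, $T$ and the order of the moment under consideration. They do not depend on $\gamma$ or on the parameters $U,y,h,\eta,\delta$ below. Until Section~\ref{SS:ident} we write $u$ for $u^\gamma$, and we put $\bar R=\sum_jw_jR^j$.

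We use the majorant $\omega_\delta(x)=\delta^{-1}e^{-c|x|/\sqrt\delta}$, where $c>0$ may decrease from line to line. With this convention,
\[
\omega_\delta*\omega_{\delta'}\le C\omega_{\delta+\delta'},\qquad |x|\,\omega_\delta\le C\sqrt\delta\,\omega_\delta,\qquad \omega_\delta(x+z)\le C\omega_\delta(x)\ \text{ for }|z|\le C\sqrt\delta .
\]

\subsection{The linear semigroup}

Write $\sT_rf(x,i)=\sum_j\int G_r^{ij}(x'-x)f(x',j)\,dx'$. The following lemma is proved in Appendix~\ref{A:kernel}.

\begin{lemma}\label{lem:kernel}
We have $G_r\geq0$, $\sT_rw=w$, and for all $r>0$,
\begin{equation}\label{eq:K1}
\int\big(G^{ij}_r+\sqrt r\,|\nabla G_r^{ij}|\big)e^{|x|/\sqrt{r+\eps^2}}\,dx\le C .
\end{equation}
For $r\ge\eps^2$,
\begin{equation}\label{eq:K2}
G_r^{ij}+\sqrt r\,|\nabla G_r^{ij}|\le C\omega_r,\qquad |G_r^{ij}-w_i\varpi_jp_r|\le C\eps r^{-1/2}\omega_r .
\end{equation}
\end{lemma}

Suppose that $\eta\ge\eps^2$ and that $\phi$ is a function on $E\times E$ with $|\phi|\le C\omega_\eta\otimes\omega_\eta$. Put $\bar\phi=\sum_{i,j}\varpi_i\varpi_j\iint\phi((x,i),(x',j))\,dx\,dx'$. The lemma gives
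\begin{align}
|\phi_r|+\sqrt r\,|\nabla\phi_r|&\le C\omega_{\eta+r}\otimes\omega_{\eta+r} &&(r>0),\label{eq:phi1}\\
|\phi_r-\bar\phi\,(wp_r)\otimes(wp_r)|&\le C(\eta/r)^{1/2}\omega_r\otimes\omega_r&&(r\ge\eta).\label{eq:phi2}
\end{align}
For \eqref{eq:phi1}, use \eqref{eq:K1} if $r\le\eta$ and \eqref{eq:K2} otherwise. For \eqref{eq:phi2}, use \eqref{eq:K2} and the bound $|p_r(x-z)-p_r(x)|\le C|z|r^{-1/2}(\omega_r(x)+\omega_r(x-z))$. The analogue of \eqref{eq:phi1} holds for functions of one molecule.

Fix an even, smooth, compactly supported probability density $\chi$. With the notation $F^\eps=\eps^{-2}F(\cdot/\eps)$, define
\begin{equation}\label{eq:phimic}
\phi^{\mathrm{mic}}((x,i),(x',j))=\tfrac12\big(\chi^\eps(x)+\chi^\eps(x')\big)\,q^\eps_{ij}(x-x').
\end{equation}
This function satisfies the hypothesis above with $\eta=\eps^2$, and $\bar\phi^{\mathrm{mic}}=-b$. At $\eps=1$, integrating its translates gives $q$. Hence $\mathsf m(r)=\sum_i\varpi_i\int\cB\phi^{\mathrm{mic}}_r(x,i)\,dx$. The function $\mathsf m$ is bounded. By \eqref{eq:phi2}, \eqref{eq:sigma} and $\int p_r^2=(8\pi Dr)^{-1}$,
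\begin{equation}\label{eq:masym}
\mathsf m(r)=-bc_*/r+O(r^{-3/2})\qquad(r\ge1).
\end{equation}

\subsection{Localization}

For $\eps^2\le\delta\le1$, the initial number of molecules in a ball of radius $\sqrt\delta$ is Poisson with mean at most $C\gamma\delta$. It exceeds a large multiple of $\gamma\delta^{1-\kappa}$ with probability at most $e^{-\gamma^\kappa}$. By a union bound over dyadic $\delta$ and a grid of balls, with probability tending to one,
\[
\delta^\kappa P_\delta|\mu_0|\le C\qquad\text{for all }\delta\in[\eps^2,1].
\]
We condition on this event.

Let $U_0$ be a large constant. For a level $U\in[U_0,\log\gamma]$, put $U_y=U(1+|y|)^\kappa$. Let $\tau=\tau_U$ be the first time at which a molecule leaves the ball $B(0,\gamma^{1/2})$, or at which
\[
\delta^\kappa P_\delta|\mu_t|(y)\ge U_y\qquad\text{for some $y\in\R^2$ and $\delta\in[\eps^2,1]$.}
\]
Before $\tau$, each molecule takes part in slow reactions at rate at most $C\gamma^{2\kappa}$. Covering by balls of radius $\sqrt\delta$ shows that, for $t<\tau$ and $\eps^2\le\delta\le T+4$,
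\begin{equation}\label{eq:crude}
\omega_\delta*|\mu_t|(y)\le CU_y\delta^{-\kappa},\qquad \omega_\delta*|\mu_t|\le C\gamma^{2\kappa},\qquad\omega_\delta*|R_t|\le C\gamma^{4\kappa}.
\end{equation}

Fix $n\ge2$ and write $\|Y\|_{n,t}=\|1_{\{t<\tau\}}Y\|_{L^n}$. This quantity decreases in $t$.

All martingales are estimated as follows. Let $M$ be the martingale part of a functional of $\mu_s$, stopped at $\tau$. Suppose that a reaction at $x$ changes the functional by at most $\eps^2F_s(x)$, and that its gradient with respect to a molecule at $x$ is at most $\eps^2F'_s(x)$. Before $\tau$ each molecule reacts at rate at most $C\eps^{-2}$. The Burkholder inequality with predictable bracket~\cite{LLP} therefore gives
\begin{equation}\label{eq:BDG}
\big\|\sup|M|\big\|_{L^n}\le C\operatorname{ess\,sup}\Big[\Big(\int1_{\{s<\tau\}}\la|\mu_s|,F_s^2+\eps^2F_s'^2\ra\,ds\Big)^{1/2}+\eps^2\sup_{s,x}F_s(x)\Big].
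\end{equation}

Let $\Upsilon_y(x)=(1+|x-y|)^{-4}$, and let $\cT_y$ be the set of functions $g$ with $|g|+|\nabla g|+|\nabla^2g|\le\Upsilon_y$. For $r,\delta\le T+4$, $m\le6$ and $t<\tau$,
\[
\sT_r\Upsilon_y+\omega_\delta*\Upsilon_y\le C\Upsilon_y,\qquad\int\Upsilon_y(x)U_x^m\,dx\le CU_y^m,\qquad\int\Upsilon_y(x)U_x^m\,|\mu_t|(dx)\le CU_y^{m+1},
\]
and $p_\delta(\cdot-y)\in C\delta^{-2}\cT_y$. We measure the slow drift by
\[
\Theta=1+\sup\Big\{U_y^{-3}(t\delta)^{1/8}\,\|P_\delta\bar R_t(y)\|_{n,t}:\ 0<t\le T,\ \eps^2\le\delta\le1,\ y\in\R^2\Big\}.
\]
This is finite by \eqref{eq:crude}. We shall show that it is bounded uniformly in $\gamma$ and $U$.

\subsection{Linear and quadratic observables}

Let $R_t\sT_r(y,j)=\sum_i G_r^{ij}*R_t^i(y)$, and define $\mu_t\sT_r$ in the same way.

\begin{lemma}\label{lem:linear}
For $0<t\le T$ and $g\in\cT_y$,
\begin{align}
\|R_t\sT_r(y,j)\|_{n,t}&\le C\Theta U_y^3(tr)^{-1/8} &&(\eps^2\le r\le T+4),\label{eq:La}\\
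\|\la\bar R_t,g\ra\|_{n,t}&\le C\Theta U_y^3t^{-1/8},\label{eq:Lb}\\
\|\la\mu_t^i-\varpi_iu_t,g\ra\|_{n,t}&\le CU_y\eps^{1/2}&&(t\ge\eps),\label{eq:Lc}\\
\|\la u_t-u_{t-r},g\ra\|_{n,t}&\le C\Theta U_y^3(r+\eps^2)^{1/2}&&(0\le r\le t\wedge1).\label{eq:Ld}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:K2} and \eqref{eq:crude},
\[
R_t\sT_r(y,j)=\varpi_jP_r\bar R_t(y)+O(\gamma^{4\kappa}\eps r^{-1/2}).
\]
The error is $O(r^{-4\kappa})$, because $r\ge\eps^2$. This gives \eqref{eq:La}, using $P_r=P_{r-1}P_1$ when $r>1$.

For \eqref{eq:Lb}, write $g=P_1g-D\int_0^1P_\delta\Delta g\,d\delta$. Use Minkowski's inequality and the definition of $\Theta$ when $\delta\ge\eps^2$. By \eqref{eq:crude}, the range $\delta<\eps^2$ contributes $O(\eps^2\gamma^{4\kappa})$.

For \eqref{eq:Lc}, note that $\la\mu_t^i-\varpi_iu_t,g\ra=\la\mu_t,mg\ra$, where $m_j=\delta_{ij}-\varpi_iw_j$. Apply \eqref{eq:mild} on $[t-\eps,t]$. Since $\varpi\cdot m=0$, \eqref{eq:K2} gives $|\sT_\eps(mg)|\le C\eps^{1/2}\Upsilon_y$. The drift is $O(\eps\gamma^{4\kappa})$. By \eqref{eq:BDG} with $F=F'=C\Upsilon_y$, the martingale is $O((U_y\eps)^{1/2})$.

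For \eqref{eq:Ld}, we have $|\cG(wg)|\le C\Upsilon_y$, because $Aw=0$ and the displacements are centered. So $\cG$ contributes $O(U_yr)$ to the increment. The slow drift contributes $O(\Theta U_y^3r^{7/8})$ by \eqref{eq:Lb}. The martingale contributes $O((U_yr)^{1/2}+\eps^2)$.
\end{proof}

\begin{proposition}\label{prop:quad}
Let $\eps^2\le\eta\le h^2\le1$ and $2h\le t\le T$. Let $\phi$ be symmetric, with
\[
|\phi|+\gamma^{-21}|\nabla\phi|\le C\omega_\eta\otimes\omega_\eta .
\]
For $g\in\cT_y$, put
\[
\psi(\xi,\xi')=\int g(z)\phi(\xi-z,\xi'-z)\,dz,\qquad c(\phi,h)=\int_0^h\sum_i\varpi_i\int\cB\phi_r(x,i)\,dx\,dr .
\]
Then
\[
\big\|\la\mu_t^{(2)},\psi\ra-\bar\phi\,\la(P_hu_{t-h})^2,g\ra-c(\phi,h)\la u_t,g\ra\big\|_{n,t}\le C\Theta U_y^5h^{1/4}.
\]
\end{proposition}

\begin{proof}
We estimate the five terms of \eqref{eq:pair}, using $\eps\le h$ throughout. Since $\sT_r$ commutes with translations, \eqref{eq:phi1} gives
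\begin{equation}\label{eq:psi}
|\psi_r(\xi,\xi')|+\max(\sqrt r,\gamma^{-21})\,|\nabla\psi_r(\xi,\xi')|\le C\Upsilon_y(x)\,\omega_{\eta+r}(x-x').
\end{equation}

\emph{The initial term.} Adding the diagonal to $\mu^{(2)}_{t-h}$ costs $O(U_y\eps^2/h)$. By \eqref{eq:phi2} and \eqref{eq:crude},
\[
\la\mu_{t-h}\otimes\mu_{t-h},\psi_h\ra=\bar\phi\,\la(P_hu_{t-h})^2,g\ra+O\big(U_y^2h^{-2\kappa}(\eta/h)^{1/2}\big).
\]
Both errors are $O(U_y^2h^{1/4})$.

\emph{The branching term.} Let $m_i(r)=\int\cB\phi_r(x,i)\,dx$. From $|\cB\phi_r|\le C(\eta+r)^{-1}\omega_{\eta+r}$ we get
\[
|m(r)|\le C(\eta+r)^{-1},\qquad|\cB\psi_r-m(r)g|\le C(\eta+r)^{-1/2}\Upsilon_y .
\]
Replacing $\cB\psi_r$ by $m(r)g$ thus costs $O(U_yh^{1/2})$. By \eqref{eq:Lc} and \eqref{eq:Ld}, replacing $\la\mu_{t-r},m(r)g\ra$ by $(\varpi\cdot m(r))\la u_t,g\ra$ costs at most
\[
C\Theta U_y^3\int_0^h\frac{\eps^{1/2}+(r+\eps^2)^{1/2}}{\eta+r}\,dr\le C\Theta U_y^3\big(\eps^{1/2}\log\gamma+h^{1/2}\big)\le C\Theta U_y^3h^{1/4}.
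\]
What remains is $c(\phi,h)\la u_t,g\ra$.

\emph{The slow drift.} For $r\geq\eps^2$ and $s=t-r\ge h$,
\[
\la R_s\otimes\mu_s,\psi_r\ra=\iint\psi(\xi,\xi')\,R_s\sT_r(\xi)\,\mu_s\sT_r(\xi')\,d\xi\,d\xi' .
\]
On $\{s<\tau\}$ the last factor is at most $CU_{x'}r^{-\kappa}$. By \eqref{eq:La} and Minkowski's inequality, the norm of the integral is at most $C\Theta U_y^4(hr)^{-1/8}r^{-\kappa}$. Integrating in $r$ gives $C\Theta U_y^4h^{3/4-\kappa}$. By \eqref{eq:crude} and \eqref{eq:psi}, the range $r<\eps^2$ contributes $O(\eps^2\gamma^{6\kappa})=O(h)$.

\emph{The diagonal correction.} By \eqref{eq:psi} and the bound on the rate of slow reactions, $|\mathcal D_r|\le C\eps^2\gamma^{4\kappa}(\eta+r)^{-1}$. Its integral is $O(h)$.

\emph{The martingale.} By \eqref{eq:psi} and \eqref{eq:crude}, we may use \eqref{eq:BDG} with
\[
F_{t-r}(x)=C\Upsilon_y(x)U_x(\eta+r)^{-\kappa},\qquad F'_{t-r}=\min(r^{-1/2},\gamma^{21})F_{t-r}.
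\]
The integral in \eqref{eq:BDG} is at most $CU_y^3(h^{1-2\kappa}+\eps^2\gamma^{2\kappa}\log\gamma)\le CU_y^3h^{1/2}$. The jumps are $O(U_yh)$.
\end{proof}

\begin{corollary}\label{cor:drift}
Let $\eps\le h\le1$, $2h\le t\le T$ and $g\in\cT_y$. With $c_h=\theta_\gamma+bc_*\log(1/h)$,
\[
\big\|\la\bar R_t+b(P_hu_{t-h})^2-c_hu_t,\,g\ra\big\|_{n,t}\le C\Theta U_y^5h^{1/4}.
\]
\end{corollary}

\begin{proof}
Take $\phi=\phi^{\mathrm{mic}}$ and $\eta=\eps^2$. The reactants and products of a reaction lie within $C\eps$ of each other. Hence, on $\{t<\tau\}$,
\[
\la\bar R_t,g\ra=\la\mu_t^{(2)},\psi\ra+\Lambda\sum_{\ell\in\cL_1}k_\ell'e_\ell\la\mu_t^{i_\ell},g\ra+O(\eps\gamma^{4\kappa}).
\]
By \eqref{eq:Lc} and Assumption~\ref{as:nondeg}, the second term is $\Lambda\la u_t,g\ra$ up to an error of norm $O(U_y\eps^{1/2}\log\gamma)$. By scaling and \eqref{eq:masym},
\[
c(\phi,h)=\int_0^{\gamma h}\mathsf m(r)\,dr=-bc_*\log(\gamma h)-c_0+O(h^{1/2}).
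\]
So $\Lambda+c(\phi,h)=c_h+O(h^{1/2})$, and Proposition~\ref{prop:quad} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:Theta}
If $U_0$ is large enough, depending on $n$, then $\Theta\le C$.
\end{lemma}

\begin{proof}
Given $t,\delta,y$, let $h=\min(t/2,\ \delta^8U_y^{-12})$. If $h\ge\eps$, apply Corollary~\ref{cor:drift} to $p_\delta(\cdot-y)\in C\delta^{-2}\cT_y$, and bound the two main terms by \eqref{eq:crude}. This gives
\[
\|P_\delta\bar R_t(y)\|_{n,t}\le CU_y^2h^{-2\kappa}+C\Theta U_y^2 .
\]
If $h<\eps$, then \eqref{eq:crude} bounds the same norm by $C\gamma^{4\kappa}\le Ch^{-8\kappa}$. Now
\[
h^{-8\kappa}\le CU_y^{96\kappa}(t\delta)^{-64\kappa}\le CU_y(t\delta)^{-1/8}.
\]
Hence $\Theta\le C+C\Theta/U$. Since $\Theta$ is finite, the claim follows.
\end{proof}

\subsection{Tightness}

So far we have not used the sign of $b$. It enters in the following a priori bound.

\begin{proposition}\label{prop:apriori}
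For every $N$ there is $C_N$ such that $\BP(\tau_U\le T)\le C_NU^{-N}$ for $U_0\le U\le\log\gamma$.
\end{proposition}

\begin{proof}
Take $n>\max(2N,4/\kappa)$. By enlarging $C_N$, we may assume that $U$ is so large that Lemma~\ref{lem:Theta} applies.

First consider exit from the ball. For $f=w\exp\sqrt{1+|x|^2}$, the drift of $\la\mu_t,f\ra$ before $\tau$ is at most $C\gamma^{2\kappa}\la\mu_t,f\ra$. So the probability that $\tau\le T$ through exit is at most $C\gamma\exp(C\gamma^{2\kappa}-\gamma^{1/2})$, which is negligible.

Suppose that $\tau\le T$ through the density condition. By a covering argument there are $\delta=2^j\eps^2\in[\eps^2,2]$ and $y\in\sqrt\delta\,\Z^2$, with $|y|\le2\gamma^{1/2}$, such that
\[
|\mu_\tau|\big(B(y,2\sqrt\delta)\big)\ge cU_y\delta^{1-\kappa}.
\]
Choose $t_*\in\delta\mathbb N$ with $t_*-\delta\le\tau\le t_*$, and put $f=wp_\delta(\cdot-y)$. By \eqref{eq:K1} and $\sT_rw=w$, we have $\sT_rf\ge c/\delta$ on $B(y,2\sqrt\delta)$ for $r\le\delta$. Therefore
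\begin{equation}\label{eq:bad}
\la\mu_\tau,\sT_{t_*-\tau}f\ra\ge cU_y\delta^{-\kappa}.
\end{equation}

We now fix $(\delta,y,t_*)$ and expand the left side by \eqref{eq:mild} with $t_0=0$. The initial term is at most $C\delta^{-\kappa}$. For the martingale, write $r=t_*-s$ and use \eqref{eq:BDG} with $F_s=\eps F_s'=C\omega_{\delta+r}(\cdot-y)$. Its supremum has $L^n$ norm at most
\[
C\Big(\int_0^{t_*}U_y(\delta+r)^{-1-\kappa}\,dr\Big)^{1/2}+C\le C(U_y\delta^{-\kappa})^{1/2}.
\]

It remains to bound the positive part of the drift. By \eqref{eq:La}, and by \eqref{eq:crude} when $r<\eps^2$,
\[
\|\la R_s,\sT_rf\ra\|_{n,s}\le CU_y^3(sr)^{-1/8}.
\]
The times with $\min(s,r)<U_y^{-4}$ therefore contribute $O(1)$.

At the other times let $g=p_{\delta+r}(\cdot-y)$, which belongs to $CU_y^8\cT_y$. Since $U_y\le C\gamma^\kappa$, \eqref{eq:K2} and \eqref{eq:crude} give
\[
\la R_s,\sT_rf\ra=\la\bar R_s,g\ra+O(\eps U_y^2\gamma^{4\kappa})=\la\bar R_s,g\ra+O(1).
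\]
Apply Corollary~\ref{cor:drift} with $h=U_y^{-52}\ge\eps$. The error is $O(U_y^{8+5-13})=O(1)$. Next replace $u_s$ by $P_hu_{s-h}$ in the term $c_h\la u_s,g\ra$. By \eqref{eq:Ld} and $|g-P_hg|\le ChU_y^8\Upsilon_y$, this costs $O(|c_h|U_y^{11}h^{1/2})=O(1)$. Up to an error that is bounded in $\|\cdot\|_{n,s}$, the drift thus equals
\[
\big\la-b(P_hu_{s-h})^2+c_hP_hu_{s-h},\,g\big\ra\le\frac{c_h^2}{4b}\le C(\log U_y)^2 ,
\]
where we used that $g$ is a probability density.

For large $U$ the initial term is less than half of the right side of \eqref{eq:bad}. By Markov's inequality, \eqref{eq:bad} has probability at most $C(U_y\delta^{-\kappa})^{-n/2}$. There are $O(1/\delta)$ choices of $t_*$, and $\sum_y(1+|y|)^{-\kappa n/2}\le C/\delta$. Summing over all choices gives
\[
CU^{-n/2}\sum_\delta\delta^{\kappa n/2-2}\le CU^{-N}.\qedhere
\]
\end{proof}

Let $\bar\tau=\tau_{\log\gamma}$, so that $\BP(\bar\tau\le T)\to0$. The next lemma removes the level $U$ from our estimates.

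\begin{lemma}\label{lem:uniform}
The random variable
\begin{equation}\label{eq:U1}
\sup\big\{\delta^\kappa(1+|y|)^{-\kappa}P_\delta|\mu_t|(y):\ t<\bar\tau\wedge T,\ \eps^2\le\delta\le1,\ y\in\R^2\big\}
\end{equation}
has all moments bounded uniformly in $\gamma$. For $g\in\cT_y$ and $0<t\le T$,
\begin{align}
\|1_{\{t<\bar\tau\}}\la\bar R_t,g\ra\|_{L^2}&\le C(1+|y|)t^{-1/8},\label{eq:U2}\\
\|1_{\{t<\bar\tau\}}\la\bar R_t-\theta u_t+bQ_\eta(u_t),g\ra\|_{L^2}&\le C(1+|y|)\eta^{1/8}&&(t\ge2\sqrt\eta),\label{eq:U3}\\
\|1_{\{t<\bar\tau\}}\la\mu_t^i-\varpi_iu_t,g\ra\|_{L^2}&\le C(1+|y|)\eps^{1/2}&&(t\ge\eps).\label{eq:U4}
\end{align}
In \eqref{eq:U3}, $\eta\le1/2$ is fixed and $\gamma$ is large depending on $\eta$.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:apriori}.

Suppose that $\|Y\|_{4,t}\le U^5\zeta$ at every level $U$. Split $\{t<\bar\tau\}$ according to the smallest level $U=2^{-j}\log\gamma\ge U_0$ with $t<\tau_U$. H\"older's inequality and Proposition~\ref{prop:apriori} then give $\|1_{\{t<\bar\tau\}}Y\|_{L^2}\le C\zeta$. Thus \eqref{eq:U2} and \eqref{eq:U4} follow from \eqref{eq:Lb} and \eqref{eq:Lc}.

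For \eqref{eq:U3}, apply Proposition~\ref{prop:quad} with $\phi=(wp_\eta)\otimes(wp_\eta)$ and $h=\sqrt\eta$. Here $\bar\phi=1$ and
\[
\la\mu_t^{(2)},\psi\ra=\la(P_\eta u_t)^2,g\ra+O(U_y\eps^2/\eta).
\]
By \eqref{eq:K2}, \eqref{eq:sigma} and dominated convergence, as $\gamma\to\infty$,
\[
c(\phi,h)\to2\sigma\int_0^h\!\int p_{\eta+r}^2\,dx\,dr=c_*\log(h/\eta)+O(\eta^{1/2}).
\]
Also $|\la u_t-P_\eta u_t,g\ra|\le CU_y\eta$. Hence
\[
\big\|\la Q_\eta(u_t)-(P_hu_{t-h})^2+c_*\log(1/h)u_t,\,g\ra\big\|_{4,t}\le CU_y^5\eta^{1/8}.
\]
Multiply by $b$, add the estimate of Corollary~\ref{cor:drift}, and use $\theta_\gamma\to\theta$.
\end{proof}

\begin{proposition}\label{prop:tight}
The processes $u^\gamma$ are tight in $\mathbb D_\cM[0,T]$, and their limit points are continuous.
\end{proposition}

\begin{proof}
We may stop at $\bar\tau$. For a Schwartz function $g$,
\begin{equation}\label{eq:weak}
\la u^\gamma_t-u^\gamma_0,g\ra=\int_0^t\big(\la\mu_s,\cG(wg)\ra+\la\bar R_s,g\ra\big)ds+M^\gamma_t(g).
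\end{equation}
Taylor's formula and rotation invariance give $\cG(wg)=d\,\Delta g+O(\eps\Upsilon_0)$. The predictable quadratic variation of $M^\gamma(g)$ has density
\[
\sum_i2\sigma_i\la\mu_s^i,g^2\ra+O(\eps\gamma^{4\kappa}).
\]
By Lemma~\ref{lem:uniform}, this density and the drift are bounded in $L^2(\Omega\times[0,T])$. The jumps are $O(\eps^2)$. Aldous' criterion shows that $M^\gamma(g)$ and $\la u^\gamma,g\ra$ are tight, with continuous limits. Tightness of these projections implies tightness for the vague topology~\cite[Theorem 16.27]{Kallenberg}.
\end{proof}

\subsection{Identification of the limit}\label{SS:ident}

\begin{proposition}\label{prop:ident}
Every limit point $u$ of $u^\gamma$ solves \eqref{eq:rft}, with initial density $\sum_jw_j\rho_j$.
\end{proposition}

\begin{proof}
\emph{Step 1: an approximate martingale problem.} The initial value is given by the law of large numbers. By Fatou's lemma, the supremum \eqref{eq:U1} for $u$, now taken over all $\delta\in(0,1]$, has all moments. The same bound controls spatial tails uniformly in $\gamma$. So for $g\in\cT_y$, the quantities $\la u^\gamma_t,g\ra$ and $\la Q_\eta(u^\gamma_t),g\ra$ converge along with $u^\gamma$. Using \eqref{eq:U3} for $\eta'\le\eta\le1/2$, we obtain
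\begin{equation}\label{eq:cauchy}
\|\la Q_\eta(u_t)-Q_{\eta'}(u_t),g\ra\|_{L^2}\le C(1+|y|)\eta^{1/8}\qquad(t\ge2\sqrt\eta).
\end{equation}

Let $g\in\cT_y$ be a Schwartz function, and pass to a joint limit of $(u^\gamma,M^\gamma(g))$. The martingales are bounded in $L^4$. By \eqref{eq:U4}, their limit $M(g)$ is a continuous martingale with quadratic variation $2\sigma\int\la u_s,g^2\ra ds$.

In \eqref{eq:weak}, use \eqref{eq:U4} for the first term and \eqref{eq:U3} for the second. By \eqref{eq:U1} and \eqref{eq:U2}, the times $s<2\sqrt\eta$ contribute $O((1+|y|)\eta^{7/16})$. This gives
\begin{equation}\label{eq:approxMP}
\Big\|\la u_t-u_0,g\ra-\int_0^t\big(\la u_s,D\Delta g+\theta g\ra-b\la Q_\eta(u_s),g\ra\big)ds-M_t(g)\Big\|_{L^2}\le C(1+|y|)\eta^{1/8}.
\end{equation}

\emph{Step 2: decay in space.} Let $g_y(x)=\exp(-\sqrt{1+|x-y|^2})$ and $\mathsf u_y(t)=\E\la u_t,g_y\ra$. We have $g_y\in C\cT_y$ and $|\Delta g_y|+P_\eta g_y\le Cg_y$. Moreover $-Q_\eta(u)\le c_*\log(1/\eta)P_\eta u$. Taking expectations in \eqref{eq:approxMP} at two times gives
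\[
\mathsf u_y(t)\le\mathsf u_y(t_0)+C_1\log(1/\eta)\int_{t_0}^t\mathsf u_y(s)\,ds+C(1+|y|)\eta^{1/8}.
\]
For $t-t_0\le1/(16C_1)$, apply Gronwall's lemma with $\eta=\frac12(1+|y|)^{-8N}$ to get
\[
\mathsf u_y(t)\le C(1+|y|)^{N/2}\big(\mathsf u_y(t_0)+(1+|y|)^{1-N}\big).
\]
So decay faster than every power of $|y|$ propagates over time steps of fixed length. It holds at time zero, and hence uniformly on $[0,T]$.

Now $\|P_\eta u_t(y)\|_{L^1}\le C\eta^{-1}\mathsf u_y(t)$ and $\|P_\eta u_t(y)\|_{L^8}\le C\eta^{-\kappa}(1+|y|)^\kappa$. The inequality $\|Y\|_{L^4}\le\|Y\|_{L^1}^\kappa\|Y\|_{L^8}^{1-\kappa}$ yields
\begin{equation}\label{eq:decay}
\|P_\eta u_t(y)\|_{L^4}\le C\eta^{-2\kappa}(1+|y|)^{-3},\qquad\|Q_\eta(u_t)(y)\|_{L^2}\le C\eta^{-4\kappa}(1+|y|)^{-3}.
\end{equation}
Integrating the first bound in $y$ gives $\sup_{t\le T}\E\la u_t,1\ra^4<\infty$.

\emph{Step 3: the renormalized square.} Let $\eta'\in[\eta/2,\eta]$, $\delta\le1$ and $t\ge2\sqrt\eta$. Apply \eqref{eq:cauchy} to $p_\delta(\cdot-y)$, and take a geometric mean with \eqref{eq:decay}, with weights $1/16$ and $15/16$. We find
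\[
\big\|P_\delta\big(Q_\eta(u_t)-Q_{\eta'}(u_t)\big)(y)\big\|_{L^2}\le C\delta^{-1/8}\eta^{1/128-4\kappa}(1+|y|)^{-2}.
\]
By the Fourier transform, $\|F\|_{H^{-1/2}}^2\le C\int_0^1\delta^{-1/2}\|P_\delta F\|^2_{L^2(\R^2)}\,d\delta$. For $t<2\sqrt\eta$ we use \eqref{eq:decay} alone. Altogether,
\[
\|Q_\eta(u)-Q_{\eta'}(u)\|_{L^2(\Omega\times[0,T];H^{-1/2})}\le C\eta^{1/128-4\kappa}.
\]
The exponent is positive, so $Q_\eta(u)$ is Cauchy. Letting $\eta\to0$ in \eqref{eq:approxMP} identifies $M(g)$ with the process in Definition~\ref{def:sol}.
\end{proof}

\subsection{Uniqueness of the limiting solution}

Let $H^\infty=\bigcap_mH^m(\R^2)$. By density, the martingale problem extends to test functions in $H^\infty$. It also has the usual mild form, with semigroup $e^{\theta t}P_t$.

\begin{lemma}\label{lem:cov}
Let $u$ be a solution with initial density in $C_c(\R^2)$. Then for $F\in H^\infty$,
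\[
\int_0^T\E\la u_t,F\ra^2\,dt\le C\|F\|^2_{H^{-1/2}} .
\]
\end{lemma}

\begin{proof}
The mild form writes $\la u_t,F\ra$ as the sum of an initial term, a drift and a martingale term. We have $\|P_tu_0\|_{H^{1/2}}\le Ct^{-1/4}$, and $P_r$ maps $H^{-1/2}$ to $H^{1/2}$ with norm at most $Cr^{-1/2}$. By Young's inequality, the first two terms satisfy the claimed bound.

The semigroup $P_r$ also maps $H^{-1/2}$ to $L^\infty$, with norm at most $Cr^{-3/4}$. Taking expectations in the mild form shows that $\E u_s\le\mathsf a(s)\,dx$, where
\[
\mathsf a(s)=C+C\int_0^s(s-r)^{-3/4}\,\E\|\wick{u_r^2}\|_{H^{-1/2}}\,dr .
\]
This function is integrable on $[0,T]$. The martingale term therefore contributes at most
\[
C\int_0^T\!\!\int_0^t\mathsf a(s)\|P_{t-s}F\|_{L^2}^2\,ds\,dt\le C\int_0^T\|P_rF\|^2_{L^2}\,dr\le C\|F\|_{H^{-1}}^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:unique}
Solutions with initial density $0\le f\in C_c(\R^2)$ are unique in law, are Markov, and satisfy \eqref{eq:dual}.
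\end{proposition}

\begin{proof}
Let $u$ be any solution starting from $f$, with filtration $(\mathcal F_t)$. Let $v$ be an independent solution starting from $0\le g\in C_c(\R^2)$, which exists by Proposition~\ref{prop:ident}. Fix $t_0\ge0$ and a bounded $\mathcal F_{t_0}$-measurable variable $\Xi$. Put $\nu=b/\sigma$ and
\[
H=\exp\big(-\nu\la u_{t_0+s},P_\eta v_r\ra\big),\qquad\varphi_\eta(s,r)=\E[\Xi H].
\]
Apply It\^o's formula to $u$, with the independent test function $P_\eta v_r\in H^\infty$. Since $\nu^2\sigma=\nu b$, we get, omitting the time arguments,
\[
\partial_s\varphi_\eta=\E\Big[\Xi H\Big(-\nu\la u,(D\Delta+\theta)P_\eta v\ra+\nu b\la P_\eta\wick{u^2},v\ra+\nu b\la u,(P_\eta v)^2\ra\Big)\Big].
\]
The formula for $\partial_r\varphi_\eta$ is the same with $u$ and $v$ exchanged. Both derivatives are integrable on $[0,T]^2$.

Let $Z_\eta^u=P_\eta\wick{u^2}-Q_\eta(u)$, and define $Z^v_\eta$ likewise. The two counterterms $c_*\log(1/\eta)\la u,P_\eta v\ra$ cancel, so
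\[
\partial_s\varphi_\eta-\partial_r\varphi_\eta=\nu b\,\E\Big[\Xi H\big(\la Z^u_\eta,v\ra-\la Z^v_\eta,u\ra\big)\Big].
\]
By Definition~\ref{def:sol}, $Z_\eta^u$ and $Z^v_\eta$ tend to zero in $L^2(\Omega\times[0,t_0+T];H^{-1/2})$. Each is independent of the measure with which it is paired. Since $0\le H\le1$, Lemma~\ref{lem:cov} gives
\[
\int_0^T\!\!\int_0^T|\partial_s\varphi_\eta-\partial_r\varphi_\eta|\,ds\,dr\to0 .
\]

For a function that is absolutely continuous in each variable, with integrable partial derivatives, \cite[Lemma 4.4.10]{EK} states that for almost every $t$,
\[
\varphi_\eta(t,0)-\varphi_\eta(0,t)=\int_0^t(\partial_s\varphi_\eta-\partial_r\varphi_\eta)(s,t-s)\,ds .
\]
Since $P_\eta g\to g$ uniformly, it follows that for every bounded time interval $I$,
\begin{equation}\label{eq:cond}
\int_I\E\big[\Xi\,e^{-\nu\la u_{t_0+t},g\ra}\big]dt=\lim_{\eta\to0}\E\big[\Xi\,\Psi_\eta(u_{t_0})\big],\qquad\Psi_\eta(\mathsf z)=\int_I\E\,e^{-\nu\la\mathsf z,P_\eta v_t\ra}\,dt .
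\end{equation}
The functions $\Psi_\eta$ do not depend on the solution $u$, and the integrand on the left is continuous in $t$.

Taking $t_0=0$ and $\Xi=1$ gives \eqref{eq:dual}. Next let $\Xi$ be a function of finitely many values of $u$ up to time $t_0$. Laplace functionals determine the law of a random measure, so \eqref{eq:cond} determines the finite-dimensional distributions of $u$ by induction.

Finally, \eqref{eq:cond} exhibits $\int_I\E[e^{-\nu\la u_{t_0+t},g\ra}\mid\mathcal F_{t_0}]\,dt$ as a weak $L^2$ limit of functions of $u_{t_0}$. It is therefore a function of $u_{t_0}$. Shrinking $I$ to a point gives the Markov property.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:kernel}}\label{A:kernel}

By scaling we may take $\eps=1$. Since $Aw=0$, the operator $f\mapsto w^{-1}\cG(wf)$ generates a Markov process $(X,I)$. Here $I$ is a finite Markov chain, and $X$ diffuses with coefficient $D_I$ and makes bounded centered jumps at bounded rates.

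Let $Y_r$ be the sum of the jumps up to time $r$. It is a martingale with $\E e^{\zeta\cdot Y_r}\le e^{Cr|\zeta|^2}$ for $|\zeta|\le2$. Hence $\E\exp(|Y_r|/\sqrt{1+r})\le C$. Conditioning on the chain and the jumps gives
\[
G_r^{ij}(x)=\frac{w_i}{w_j}\,\E_i\big[1_{\{I_r=j\}}\,\mathsf g_{V_r}(x-Y_r)\big],\qquad V_r=2\int_0^rD_{I_s}\,ds,
\]
where $\mathsf g_V$ is the centered Gaussian density with variance $V$ in each coordinate. As $V_r$ is comparable to $r$, we have
\[
\mathsf g_{V_r}(x)+\sqrt r\,|\nabla\mathsf g_{V_r}(x)|\le Cr^{-1}e^{-2|x|/\sqrt r}.
\]
This proves \eqref{eq:K1} and the first bound in \eqref{eq:K2}. The representation also shows that $|\widehat G_r(\zeta)|\le Ce^{-cr|\zeta|^2}$.

For the second bound, write $\widehat G_r(\zeta)=e^{r\mathsf M(\zeta)}$. By rotation invariance,
\[
\mathsf M(\zeta)=A-|\zeta|^2B+O(|\zeta|^4),\qquad\text{where }\varpi Bw=D .
\]
Zero is a simple eigenvalue of $A$, and the others have negative real parts. By perturbation theory, for $|\zeta|\le\zeta_0$ the leading eigenvalue of $\mathsf M(\zeta)$ is $-D|\zeta|^2+O(|\zeta|^4)$. Its eigenprojection is $(w_i\varpi_j)+O(|\zeta|^2)$. Thus, for $|\zeta|\le\zeta_0$,
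\[
\big|\widehat G_r^{ij}(\zeta)-w_i\varpi_je^{-Dr|\zeta|^2}\big|\le C(|\zeta|^2+r|\zeta|^4)e^{-cr|\zeta|^2}+Ce^{-cr}.
\]
For $|\zeta|>\zeta_0$ we use the Gaussian bound on $\widehat G_r$. Fourier inversion gives $|G^{ij}_r-w_i\varpi_jp_r|\le Cr^{-2}$ for $r\ge1$. The geometric mean of this bound and the bound $C\omega_r$ is $Cr^{-1/2}\omega_r$. \qed

\section{Reduction to smooth reaction kernels}\label{A:BV}

Let $\tilde K_\ell$ be the convolution of $K_\ell$ with $\chi$ rescaled to length $\gamma^{-20}$. Extend the placement rule to the slightly larger support. Then $\int\tilde K_\ell=\int K_\ell$ and $|\nabla\tilde K_\ell|\le C\gamma^{20}$. Since $K_\ell$ is bounded and of bounded variation,
\[
\|K_\ell-\tilde K_\ell\|_{L^2}^2\le C\|K_\ell-\tilde K_\ell\|_{L^1}\le C\gamma^{-20}.
\]
The constants $D,\sigma,b$ are unchanged. The constant $c_0$ changes by $o(1)$, by dominated convergence and the uniformity of \eqref{eq:masym}. So Section~\ref{S:proof} applies to the smoothed system.

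Couple the two systems so that they agree until a reaction occurs in only one of them. A pair of molecules causes such an event at rate at most $\sum_\ell|K_\ell-\tilde K_\ell|((x-x')/\eps)$.

Up to time $\bar\tau\wedge T$, the smoothed system has at most $C\gamma^3$ molecules at once, and at most $C\gamma^4$ reactions in expectation. Regard every product as a new molecule. Then the expected number of pairs that ever coexist is at most $C\gamma^7$. While a pair exists, its separation is a Brownian motion, whose density after time $s$ has $L^2$ norm at most $Cs^{-1/2}$. By the Cauchy--Schwarz inequality, each pair causes a disagreement with probability at most $C\gamma^{-10}$.

The two systems therefore agree on $[0,T]$ with probability at least $1-C\gamma^{-3}-\BP(\bar\tau\le T)$, which tends to one. \qed

\end{document}
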